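\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\title{On the generic failure of resolution by Nash blowups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nash}{\mathrm{N}}

\begin{document}

\begin{abstract}
The Nash blowup of a $d$-dimensional variety is the Proj of the Rees algebra of the $d$th exterior power of its module of differentials. In characteristic zero, we prove that iterated Nash blowups resolve every cyclic quotient singularity if $d=2$, and almost none if $d\geq 3$. If $d\geq 4$, normalized Nash blowups also fail for almost all isolated cyclic quotient singularities, and for almost all Brieskorn--Pham hypersurfaces $x_0^{a_0}+\dots+x_d^{a_d}=0$.
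\end{abstract}

\maketitle

\section{Introduction}

Let $X=\mathrm{Spec}(R)$ be a variety of dimension $d$ over an algebraically closed field $k$ of characteristic zero. Two Rees algebras record how the tangent spaces of $X$ degenerate at its singular points. The first is $\mathcal{R}(\Omega_k(R))$, whose Cohen--Macaulay property was studied by Simis, Ulrich and Vasconcelos \cite{SUV} and by Costantini and Dang \cite{CD}. The second is $\mathcal{R}(\wedge^d\Omega_k(R))$, whose Proj is the \emph{Nash blowup} of $X$. Semple \cite{Semple} and Nash asked whether iterating this construction resolves the singularities of $X$. The same question is asked for the \emph{normalized} Nash blowup, in which each step is followed by normalization.

This article determines how often these procedures succeed on two classical families of isolated singularities. Nash blowups resolve curves \cite{Nobile}, and normalized Nash blowups resolve surfaces \cite{GS,Spivakovsky}. In higher dimension, Castillo, Duarte, Leyton-\'Alvarez and Liendo discovered the following.

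\begin{thm}[\cite{CDLL4,CDLL3}]\label{known}
For every $d\geq 3$ there is a toric variety of dimension $d$ that is not resolved by Nash blowups. For every $d\geq4$ there is one that is not resolved by normalized Nash blowups either.
\end{thm}

These examples were found by computer, and they look exceptional. Further examples, including toric hypersurfaces and cyclic quotients, appear in \cite[Theorem 31]{CDLLc}. However, the same paper reports that a database of 1.5 million cones contains no isolated singularity on which normalized Nash blowups fail. One could therefore still hope that the procedure works for isolated singularities, or at least for typical ones.

Our main result, Theorem~\ref{main}, shows that failure is the rule. Among the isolated cyclic quotient singularities of dimension $d$ and order $n$, the proportion resolved by Nash blowups tends to zero as $n\to\infty$, for every $d\geq3$. For $d\geq4$ the same holds for normalized Nash blowups. In dimension two the opposite happens: Nash blowups, without normalization, resolve all normal toric surfaces. This had been proved for special families \cite{Rebassoo,DS} and tested by computer \cite{CDLLc}.

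In Theorem~\ref{Brieskorn} we prove that, for $d\geq4$, normalized Nash blowups also fail for a set of Brieskorn--Pham singularities of density one. For all these hypersurfaces the first Rees algebra $\mathcal{R}(\Omega_k(R))$ is a complete intersection.

The proofs start from the two periodic semigroups of \cite{CDLL4,CDLL3}. The new point is that each of them traps a whole \emph{open set} of simplicial cones. Ergodicity of the diagonal flow on the space of lattices then moves almost every cone into this open set. All computations are carried out by hand below. Our methods do not decide whether normalized Nash blowups resolve threefolds.

\section{Preliminaries}

This section fixes notation and recalls the description of Nash blowups of toric varieties, together with two results that we use without proof. Throughout, $k$ is algebraically closed of characteristic zero.

The Rees algebra $\mathcal{R}(E)$ of a module over a domain is its symmetric algebra modulo torsion. For a variety $X$ of dimension $d$, set $\Nash(X)=\mathrm{Proj}\,\mathcal{R}(\wedge^d\Omega_X)$. We say that $X$ is \emph{resolved by Nash blowups} if some iterate $\Nash^m(X)$ is smooth, and similarly for normalized Nash blowups. Both operations are isomorphisms over the smooth locus, and they commute with \'etale maps and with products by smooth varieties. In particular, if $X$ is resolved, then so is every open subvariety of every iterate.

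Suppose that $X=\mathrm{Spec}(R)$ and that $u_1,\dots,u_d\in R$ are algebraically independent. The chart of $\Nash(X)$ defined by $du_1\wedge\dots\wedge du_d$ is generated over $R$ by the Jacobian determinants with respect to the $u_i$. Its coordinate ring is therefore
\begin{equation}\label{chart}
R[\,\partial f/\partial u_i \mid f\in R,\ 1\leq i\leq d\,].
\end{equation}

By a \emph{semigroup} we mean a finitely generated submonoid $\Gamma\subset\Z^d$ that generates $\Z^d$ as a group. We write $X_\Gamma=\mathrm{Spec}\,k[\Gamma]$, with monomials $\chi^\gamma$, and we call $\Gamma$ \emph{pointed} if $\Gamma\cap-\Gamma=\{0\}$. For a rational polyhedral cone $\sigma\subset\R^d$ we write $X_\sigma=X_{\sigma\cap\Z^d}$. Angle brackets denote the monoid generated by a set.

\begin{defn}
\em Let $B=\{b_1,\dots,b_d\}\subset\Gamma$ be linearly independent. The \emph{children} of a vector $\gamma=\sum c_ib_i$ are the vectors $\gamma-b_i$ for which $c_i\neq0$. We denote by $\Gamma[B]$ the semigroup generated by $B$ and the children of the elements of $\Gamma$.
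\end{defn}

Since $\partial\chi^\gamma/\partial\chi^{b_i}=c_i\chi^{\gamma-b_i}$, the ring (\ref{chart}) is $k[\Gamma[B]]$. By the Leibniz rule, it is enough to use the children of a generating set of $\Gamma$. This gives part (a) of the next statement. For part (b), see \cite{GT,GM}.

\begin{prop}\label{toric}
Let $\Gamma$ be a pointed semigroup.
\begin{itemize}
\item[(a)] For every $B$, the variety $X_{\Gamma[B]}$ is open in $\Nash(X_\Gamma)$. The saturation of $\Gamma[B]$ gives an open subset of the normalized Nash blowup.
\item[(b)] Let $\nu\colon\Z^d\to\R$ be additive, injective and positive on $\Gamma\setminus\{0\}$, and let $B_\nu\subset\Gamma$ be an independent set of $d$ elements minimizing $\sum\nu(b_i)$. Then $\Gamma[B_\nu]$ is pointed, and finitely many of the charts $X_{\Gamma[B_\nu]}$ cover $\Nash(X_\Gamma)$.
\end{itemize}
\end{prop}

\begin{lemma}\label{smooth}
Let $\Gamma'$ be $\Gamma[B]$ or its saturation. If $\Gamma'$ is pointed and $X_\Gamma$ is smooth, then $\Gamma'=\Gamma$.
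\end{lemma}

\emph{Proof}. The map $X_{\Gamma'}\to X_\Gamma$ is an equivariant open immersion. Its image contains the torus-fixed point, which lies in the closure of every orbit. Hence it is an isomorphism. $\blacksquare$\\

The next theorem is due to Rebassoo; the formulation in terms of semigroups is that of \cite{DS}. It is used only for surfaces.

\begin{thm}[\cite{Rebassoo}]\label{three}
If $\Gamma\subset\Z^2$ is a pointed semigroup generated by three elements, then $X_\Gamma$ is resolved by Nash blowups.
\end{thm}

We also need a special case of Moore's ergodicity theorem \cite[Theorem 2.2.6]{Zimmer}.

\begin{thm}[Moore]\label{Moore}
An element of $\mathrm{SL}_d(\R)$ that generates an unbounded subgroup acts ergodically on $\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$ with respect to the invariant probability measure.
\end{thm}

Finally, for $\xi=(\xi_2,\dots,\xi_d)\in\R^{d-1}$ we set
$$\sigma_\xi=\Big\{m\in\R^d \ \Big|\ m_1+\sum_{i\geq2}\xi_im_i\geq0,\ \ m_2\geq0,\ \dots,\ m_d\geq0\Big\}.$$
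Up to $\mathrm{SL}_d(\Z)$, this cone depends only on $\xi$ modulo $\Z^{d-1}$.

\section{Iterated Nash blowups of isolated singularities}

The proof of Theorem~\ref{main} rests on Propositions~\ref{dim4} and \ref{dim3}, which produce counterexamples that survive perturbation of the cone.

\begin{defn}
\em A rational simplicial cone $\tau\subset\R^d$ of dimension $d$ is \emph{persistent} if there is an open cone $C\supset\tau\setminus\{0\}$, contained in an open half-space, with the following property: for every rational polyhedral cone $\sigma$ with $\tau\subset\sigma\subset C\cup\{0\}$, the variety $X_\sigma$ is not resolved by Nash blowups. We call $\tau$ \emph{strongly persistent} if, in addition, no such $X_\sigma$ is resolved by normalized Nash blowups.
\end{defn}

By deleting finitely many rays from $C$, we can always arrange that the lattice points of $C\setminus\tau$ lie outside any prescribed bounded set.

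\begin{prop}\label{dim4}
For every $d\geq4$ there is a strongly persistent cone in $\R^d$.
\end{prop}

\emph{Proof}. We first work in $\Z^4$, with coordinates $(x,y,z,t)$. Consider the unimodular map
$$V(x,y,z,t)=(-x+y+z,\ x+t,\ -x+z,\ 3x+2t)$$
and the following vectors. Up to a change of basis, they generate the periodic semigroup of \cite{CDLL4}.
$$\begin{array}{c|c|c|c}
i & h_i & g_i=Vh_i & h_i \text{ in terms of the } g_j\\ \hline
1&(0,1,0,0)&(1,0,0,0)&g_6-g_5\\
2&(-1,0,-1,2)&(0,1,0,1)&g_4-g_2\\
3&(-2,1,-2,3)&(1,1,0,0)&g_4-g_5\\
4&(1,0,0,0)&(-1,1,-1,3)&g_1\\
5&(0,0,1,0)&(1,0,1,0)&g_6-g_3\\
6&(-2,0,-1,3)&(1,1,1,0)&g_4-g_3\\
7&(0,0,0,1)&(0,1,0,2)&g_7-g_2
\end{array}$$
In the basis $B=\{g_1,g_2,g_3,g_5\}$, the coordinates of $(x,y,z,t)$ are
$$(x-y-z+t,\ t,\ y-t,\ z).$$
For $g_4,g_6,g_7$ they are $(2,3,-2,-1)$, $(-1,0,1,1)$ and $(1,2,-1,0)$. So every difference in the last column is a child.

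Let $\tau$ be the simplicial cone
$$t\geq0,\qquad y\geq \tfrac14t,\qquad z\geq-\tfrac25t,\qquad 3x\geq y+z-\tfrac{11}{10}t.$$
It contains $g_1,\dots,g_7$, but not $h_1$. Put
$$F=3x+2t,\qquad G=3z+2t,\qquad H=y+2z+t,$$
and let $\Sigma$ be the cone on which $y,t,F,G,H$ are all non-negative. Substitution shows that $\rho=V^{-1}\tau$ is defined by
$$F\geq0,\qquad \tfrac13t+\tfrac1{12}F\geq0,\qquad \tfrac13G+\tfrac1{15}F\geq0,\qquad 2y+H+\tfrac1{10}F\geq0 .$$
Thus $\Sigma\subset\rho$. On $\tau$ we have
\begin{equation}\label{bounds}
y\geq\tfrac14t,\qquad F\geq\tfrac34t,\qquad G\geq\tfrac45t,\qquad H\geq\tfrac9{20}t,
\end{equation}
and $F$ vanishes only at the origin. Therefore
\begin{equation}\label{interior}
\tau\setminus\{0\}\subset\mathrm{int}(\rho).
\end{equation}

\emph{Claim.} If $\gamma\in\tau\cap\Z^4$ is different from $0$ and $g_2$, then $\gamma-g_1$ and all children of $\gamma$ lie in $\Sigma$.

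The values of $(y,t,F,G,H)$ on $g_1,g_2,g_3,g_5$ are
$$(0,0,3,0,0),\quad(1,1,2,2,2),\quad(1,0,3,0,1),\quad(0,0,3,3,2).$$
Write $\gamma=(x,y,z,t)$. There are three cases.
\begin{itemize}
\item If $t\geq3$, then (\ref{bounds}) and integrality give $y\geq1$, $F\geq3$, $G\geq3$ and $H\geq2$. So $\gamma-b\in\Sigma$ for all $b\in B$.
\item If $t\in\{1,2\}$, then $y\geq1$, $z\geq0$ and $x\geq0$. Hence $G,H\geq2$. Moreover $F\geq3$, because $(x,t)=(0,1)$ forces $y+z\leq1$ and so $\gamma=g_2$. Finally, $\gamma-g_5$ is a child only if $z\neq0$, and then $G\geq3$.
\item If $t=0$, then $y,z\geq0$ and $x\geq1$. Here $\gamma-g_2$ is not a child, $\gamma-g_3$ is a child only if $y\geq1$, and $\gamma-g_5$ is a child only if $z\geq1$. So the vectors in question have non-negative coordinates, and they lie in $\Sigma$.
\end{itemize}
This proves the claim. The only child of $g_2$ is $0$.

Let $\mathcal{K}$ be the class of semigroups $\Gamma$ with $g_1,\dots,g_7\in\Gamma\subset\tau$. For $\Gamma\in\mathcal{K}$, let $\Gamma'$ be $\Gamma[B]$ or its saturation. Then $\Gamma'$ contains $h_1,\dots,h_7$, and $\Gamma'\subset\rho$ by the claim. Hence $V\Gamma'\in\mathcal{K}$. Also $\Gamma'\neq\Gamma$, since $h_1\notin\tau$, so $X_\Gamma$ is singular by Lemma~\ref{smooth}. By induction, no member of $\mathcal{K}$ is resolved by Nash blowups, normalized or not.

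Now let $d\geq4$, regard $\R^4$ as a subspace of $\R^d$, and let $\pi\colon\R^d\to\R^4$ be the projection. Let $\tau_d$ be the simplicial cone generated by $\tau$ and the vectors $g_1+2e_j$ for $5\leq j\leq d$. It contains the basis
$$B_d=B\cup\{g_1+e_j\mid 5\leq j\leq d\},$$
and $\pi(\tau_d\setminus\{0\})\subset\tau\setminus\{0\}$.

Let $\gamma$ be a nonzero lattice point of $\tau_d$. Its coefficients on $g_2,g_3,g_5$ are those of $\pi(\gamma)$. So each child of $\gamma$ projects to a child of $\pi(\gamma)$ or to $\pi(\gamma)-g_1$. If $\pi(\gamma)=g_2$, then $\gamma=g_2$, because $g_2-sg_1\notin\tau$ for $s\geq\frac12$. By the claim, all children of $\gamma$ project into $\rho$.

By (\ref{interior}), there is an open cone $C\supset\tau_d\setminus\{0\}$ with $\pi(\overline{C}\setminus\{0\})\subset\mathrm{int}(\rho)$. If $\gamma\in C$ has large enough norm, then $\pi(\gamma-b)\in\rho$ for all $b\in B_d$. After shrinking $C$, this applies to all lattice points of $C\setminus\tau_d$.

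Let $\tau_d\subset\sigma\subset C\cup\{0\}$ and $\Gamma=(\sigma\cap\Z^d)[B_d]$. We have shown that $\pi(\Gamma)\subset\rho$. As $\pi(\Gamma)$ contains $h_1,\dots,h_7$, we get $V\pi(\Gamma)\in\mathcal{K}$. Furthermore $e_j\in\Gamma$ for $j\geq5$, since $e_j$ is a child of $g_1+2e_j$. Inverting the monomials $\chi^{e_j}$ gives the open subset
$$X_{\pi(\Gamma)}\times\mathbb{G}_m^{d-4}\subset\Nash(X_\sigma).$$
Neither this variety nor its normalization is resolved by either procedure. Hence $\tau_d$ is strongly persistent. $\blacksquare$\\

In dimension three the periodic semigroup is not saturated, so it cannot be protected by a cone. Instead we use a linear form, which keeps unwanted generators away from the origin.

\begin{prop}\label{dim3}
There is a persistent cone in $\R^3$.
\end{prop}

\emph{Proof}. Consider the vectors
$$\begin{array}{lll}
s_1=(1,0,0), & s_2=(0,1,0), & s_3=(0,1,2),\\
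s_4=(2,0,-1), & s_5=(1,1,1), & s_6=(3,-1,-3),\\[3pt]
p_1=(-1,1,2), & p_2=(-3,2,5), & p_3=(0,0,2),\\
p_4=(1,0,-1), & p_5=(2,-1,-1), & p_6=(3,-2,-1),
\end{array}$$
and the unimodular map
$$W(x,y,z)=x(2,-1,-3)+y(-3,2,5)+z(3,-2,-4).$$
Put $q_i=Ws_i$, $S=\langle s_1,\dots,s_6\rangle$ and $s_0=(3,0,-1)$. Define
$$B_0=\{s_0,s_2,s_1\},\quad B_1=\{s_1,s_2,s_3\},\quad B_2=\{s_1,s_2,s_6\},\quad B_3=\{p_1,p_2,p_3\},$$
and $B_{n+2}=WB_n$ for $n\geq2$. Starting from $S_0=\langle s_0,s_1,s_2,(3,1,1)\rangle$, set $S_{n+1}=S_n[B_n]$. Up to a change of basis, $S$ is the periodic semigroup of \cite{CDLL3}, where it is also observed that $S$ descends from $S_0$. We need the explicit steps.

Since $(3,1,1)=-s_0+s_2+6s_1$, we have
$$S_1=\langle s_0,s_1,s_2,s_3,(3,0,1),s_5+s_1\rangle.$$
Coordinates in $B_1$ are $(x,\,y-z/2,\,z/2)$. None of them vanishes on $s_0$, $(3,0,1)$ or $s_5+s_1$, and we obtain
$$S_2=\langle s_1,\dots,s_6,\ (2,0,1),\ (3,-1,-1),\ (3,-1,1)\rangle .$$
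Coordinates in $B_2$ are $(x+z,\,y-z/3,\,-z/3)$, and coordinates in $B_3$ are $(2x+3y,\,-x-y,\,(x-y+z)/2)$. The next two tables list all children of the generators outside these bases.
$$\begin{array}{c|ccc}
 & -s_1&-s_2&-s_6\\ \hline
s_3&p_1&p_3&p_2\\
s_4&p_4&p_5&p_1\\
s_5&p_1+p_4&p_3+p_4&2p_1\\
(2,0,1)&p_3+p_4&p_3+p_5&p_1+p_3\\
(3,-1,-1)&p_5&p_6&p_3\\
(3,-1,1)&p_3+p_5&p_3+p_6&2p_3
\end{array}$$
$$\begin{array}{c|ccc}
 & -p_1&-p_2&-p_3\\ \hline
p_4&q_1&2q_1&\text{none}\\
p_5&q_3&q_1+q_3&q_1\\
p_6&\text{none}&2q_3&q_3\\
s_1&q_5&q_1+q_5&q_4\\
s_2&q_4&q_1+q_4&q_6\\
s_6&q_1+q_5&2q_1+q_5&q_1+q_4
\end{array}$$
The first table gives $S_3=\langle s_1,s_2,s_6,p_1,\dots,p_6\rangle$. Since $p_1=q_1+q_2$, $p_2=q_2$ and $p_3=q_2+q_3$, the second gives $S_4=WS$. The same tables show that $S[B_2][B_3]=WS$. Hence $S_{2j+2}=W^jS$ for all $j\geq1$.

Let $\mu\in(0.246,0.247)$ be the real root of $\mu^3+4\mu-1$, and put
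$$\nu(x,y,z)=x+\beta y+\omega z,\qquad \beta=\frac{(2-\mu)(1-\mu)}{1+2\mu},\qquad \omega=\frac{\mu(2-\mu)}{1+2\mu}.$$
Then $\nu\circ W=\mu\nu$, with $0.88<\beta<0.89$ and $0.28<\omega<0.30$. The form $\nu$ is positive on $s_1,\dots,s_6$. Since the $S_n$ increase, it is positive on every $S_n\setminus\{0\}$. The numbers $c_n=\max\nu(B_n)$ satisfy $c_0<2.72$, $c_1<1.49$, $c_2<1.25$, $c_3<0.6$, and $c_{n+2}=\mu c_n$ for $n\geq2$. Therefore
\begin{equation}\label{total}
\sum_{n\geq0}c_n<2.72+1.49+\frac{1.85}{0.75}<7 .
\end{equation}

Now let
$$\tau=\{as_0+bs_2+cs_1\mid c\geq0,\ 6a+c\geq0,\ a+3b\geq0\}.$$
This simplicial cone contains $S_0$. We check that each of its lattice points lies in $S_0$ or has $\nu>7$.
\begin{itemize}
\item If $b\geq0$ and $a+b\geq0$, the point lies in $S_0$. This is clear for $a\geq0$. For $a<0$ the point equals $-a(3,1,1)+(a+b)s_2+(6a+c)s_1$.
\item If $b<0$, then $a\geq3|b|$, so $\nu\geq(9-3\omega-\beta)|b|>7$.
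\item If $b\geq0$ and $a+b<0$, then $b\geq1$ and $a\leq-2$. Since $c\geq6|a|$, we get $\nu\geq2(3+\omega)+\beta>7$.
\end{itemize}
In particular $\nu>0$ on $\tau\setminus\{0\}$. Choose an open cone $C\supset\tau\setminus\{0\}$ on which $\nu$ is positive and such that $\nu>7$ on the lattice points of $C\setminus\tau$.

Let $\tau\subset\sigma\subset C\cup\{0\}$, and put $\Gamma_0=\sigma\cap\Z^3$ and $\Gamma_{n+1}=\Gamma_n[B_n]$. Passing to a child at step $n$ lowers $\nu$ by at most $c_n$. By induction and (\ref{total}),
$$S_n\subset\Gamma_n\subset S_n\cup\{\gamma\mid\nu(\gamma)>7-c_0-\dots-c_{n-1}\},$$
and $\nu$ is positive on $\Gamma_n\setminus\{0\}$. So every $\Gamma_n$ is pointed. If some $X_{\Gamma_n}$ were smooth, Lemma~\ref{smooth} would give $\Gamma_m=\Gamma_n$ for all $m\geq n$. The finitely generated semigroup $\Gamma_n$ would then contain the vectors $W^js_1$, whose values $\mu^j$ are positive and tend to zero. This is impossible, so $\tau$ is persistent. $\blacksquare$\\

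One persistent cone is enough to reach almost every cone. The passage to the matrices $u(\xi)$ in the next proof is a standard argument from homogeneous dynamics.

\begin{lemma}\label{measure}
For $d\geq3$ there is an open set $\Xi\subset(\R/\Z)^{d-1}$ of full Lebesgue measure such that $X_{\sigma_\xi}$ is not resolved by Nash blowups for any rational $\xi\in\Xi$. If $d\geq4$, we can choose $\Xi$ so that the same holds for normalized Nash blowups.
\end{lemma}

\emph{Proof}. Take $\tau$ and $C$ from Proposition~\ref{dim4} or \ref{dim3}. Let $\mathcal{U}$ be the set of $g\in\mathrm{SL}_d(\R)$ such that the cone $g^{-1}(\R_{\geq0}^d)$ contains $\tau\setminus\{0\}$ in its interior and is contained in $C\cup\{0\}$. This set is open. It is nonempty, as one sees by enlarging $\tau$ slightly. It is also invariant under left multiplication by
$$a=\mathrm{diag}(2^{d-1},\tfrac12,\dots,\tfrac12).$$
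Let $\mathcal{O}$ be its image in $Y=\mathrm{SL}_d(\R)/\mathrm{SL}_d(\Z)$.

Let $u(\xi)$ be the identity matrix with its first row replaced by $(1,\xi)$, so that $\sigma_\xi=u(\xi)^{-1}(\R^d_{\geq0})$. Define
$$\Xi=\{\xi\mid u(\xi)\,\mathrm{SL}_d(\Z)\in\mathcal{O}\}.$$
This set is open and $\Z^{d-1}$-periodic. For $\xi\in\Xi$, some $\mathrm{SL}_d(\Z)$-translate of $\sigma_\xi$ lies between $\tau$ and $C\cup\{0\}$. It remains to compute the measure of $\Xi$.

Let $\mathcal{D}$ be the set of $y\in Y$ such that every point of $Y$ is a limit point of the sequence $(a^ny)_{n\geq0}$. By Theorem~\ref{Moore} and Birkhoff's ergodic theorem, $\mathcal{D}$ has full measure. Moreover $\mathcal{D}\subset\mathcal{O}$, since $\mathcal{O}$ is open, nonempty and $a$-invariant.

Let $P\subset\mathrm{SL}_d(\R)$ be the group of matrices with first row $(*,0,\dots,0)$. For $p\in P$ the sequence $a^npa^{-n}$ converges, so $p\mathcal{D}=\mathcal{D}$. The map $(p,\xi)\mapsto pu(\xi)$ is a diffeomorphism onto an open subset of $\mathrm{SL}_d(\R)$. By Fubini's theorem, $u(\xi)\,\mathrm{SL}_d(\Z)\in\mathcal{D}$ for almost every $\xi$. $\blacksquare$\\

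For normal toric surfaces no such trap exists, because every chart eventually reduces to three generators.

\begin{prop}\label{surfaces}
Every normal toric surface is resolved by Nash blowups.
\end{prop}

\emph{Proof}. It suffices to treat $X_\Gamma$, where $\Gamma\subset\Z^2$ is saturated, pointed and not free. Its minimal generators $v_0,\dots,v_r$ can be ordered so that consecutive ones form a basis and $v_{i-1}+v_{i+1}=b_iv_i$ with $b_i\geq2$ \cite[Section 10.2]{CLS}. For $\nu$ as in Proposition~\ref{toric}(b), the sequence $\nu(v_i)$ is convex. Hence $B_\nu=\{P,Q\}$ consists of two consecutive generators.

Let $A=aP-Q$ and $D=bQ-P$ be the neighboring generators, where $a,b\geq2$. From
$$v_{i-1}-v_i=(v_i-v_{i+1})+(b_i-2)v_i$$
it follows by induction that every generator beyond $A$ lies in $A+\langle A,A-P\rangle$. Its children therefore lie in $\langle P,A-P,A-Q\rangle$. The same holds on the side of $D$. Thus
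$$\Gamma[P,Q]=\langle P,Q,A,D\rangle[P,Q].$$
If $A$ or $D$ does not exist, it is omitted from this formula and Theorem~\ref{three} applies. So assume that both exist.

Let $m=\min\{a,b\}$. For $0\leq j\leq m-1$ put
$$\Lambda_j=\langle P,\ Q,\ A-iP-(j-i)Q\mid 0\leq i\leq j\rangle,$$
$$\Gamma_j=\Lambda_j+\langle D-iP-(j-i)Q\mid0\leq i\leq j\rangle .$$
For $j\leq m-2$, the listed generators other than $P$ and $Q$ have both coordinates nonzero. So $\Lambda_j[P,Q]=\Lambda_{j+1}$ and $\Gamma_j[P,Q]=\Gamma_{j+1}$. We show by descending induction on $j\geq1$ that $X_{\Gamma_j}$ is resolved whenever $\Gamma_j$ is pointed. The case $j=1$ proves the proposition. Write $U=Q-P$ and $E=A-jQ$, so that
$$\Gamma_j=\langle P,\ Q,\ E+iU,\ (b-j-1)Q+(i+1)U\mid 0\leq i\leq j\rangle.$$

Let $j=m-1$. By symmetry assume $m=b$. Then $\Gamma_j=\langle P,U,E\rangle$, and Theorem~\ref{three} applies.

Let $1\leq j\leq m-2$, and take $\nu$ as in Proposition~\ref{toric}(b) for $\Gamma_j$. By symmetry assume $\nu(U)>0$. The two generators of least value are then $\{P,Q\}$, $\{P,E\}$ or $\{E,E+U\}$. Each of these pairs is independent, so $B_\nu$ is one of them. In the first case the chart is $\Gamma_{j+1}$, and induction applies.

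In the other two cases, put $\Lambda=\Lambda_j[B_\nu]$. We claim that $\Lambda$ contains $U$, and also $Q-g$ for both $g\in B_\nu$.
\begin{itemize}
\item If $B_\nu=\{P,E\}$, then $U=Q-P$ and $Q-E$ are children of $Q=(aP-E)/(j+1)$.
\item If $B_\nu=\{E,E+U\}$, then $Q-(E+U)$ is a child of $Q$, so it suffices to show that $U\in\Lambda$. For $j\geq2$, the vector $U$ is a child of $E+2U$. For $j=1$, the inequalities $\nu(E+U)<\nu(P)$ and $\nu(E)>0$ give $2(a-2)\nu(P)<2\nu(Q)<a\nu(P)$. Hence $a=3$, and $U=P-(E+U)$ is a child of $P$.
\end{itemize}
Since $b-j-1\geq1$, the claim shows that all children of $(b-j-1)Q+(i+1)U$ lie in $\Lambda$. Therefore $\Gamma_j[B_\nu]=\Lambda$. But $X_\Lambda$ is open in $\Nash^{j+1}(X_{\Lambda_0})$, and $\Lambda_0$ has three generators. So $X_\Lambda$ is resolved by Theorem~\ref{three}. $\blacksquare$\\

We can now prove the main theorem. For $w\in((\Z/n)^\times)^d$, let $X_{n,w}$ be the quotient of $\mathbb{A}^d$ by the group of $n$th roots of unity acting with weights $w$. For $n,d\geq2$ these are exactly the isolated cyclic quotient singularities.

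\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic zero.
\begin{itemize}
\item[(a)] If $d=2$, then every $X_{n,w}$ is resolved by Nash blowups.
\item[(b)] If $d\geq3$, then the proportion of $w\in((\Z/n)^\times)^d$ for which $X_{n,w}$ is resolved by Nash blowups tends to $0$ as $n\to\infty$.
\item[(c)] If $d\geq4$, then (b) also holds for normalized Nash blowups.
\end{itemize}
\end{thm}

\emph{Proof}. Part (a) follows from Proposition~\ref{surfaces}. For (b) and (c), we may multiply $w$ by a unit and assume that $w_1=1$. The exponents of the invariant monomials are the $m\in\Z^d_{\geq0}$ for which $n$ divides $m_1+\sum_{i\geq2}w_im_i$. Replacing $m_1$ by the quotient identifies them with the lattice points of $\sigma_\xi$, where $\xi_i=-w_i/n$. Hence $X_{n,w}\cong X_{\sigma_\xi}$.

For a fixed integer $h\neq0$, the Ramanujan sum $\sum_{v\in(\Z/n)^\times}e^{2\pi ihv/n}$ has absolute value at most $|h|$, while $\varphi(n)\to\infty$. By Weyl's criterion, the points $\xi$ become equidistributed in $(\R/\Z)^{d-1}$ as $n\to\infty$. The set $\Xi$ of Lemma~\ref{measure} is open and has full measure, so the proportion of these points that lie in $\Xi$ tends to $1$. $\blacksquare$\\

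The same cones govern a basic family of graded hypersurfaces. For integers $a_0,\dots,a_d\geq2$, let $Y_a\subset\mathbb{A}^{d+1}$ be the Brieskorn--Pham hypersurface $x_0^{a_0}+\dots+x_d^{a_d}=0$.

\begin{lemma}\label{etale}
Let $d\geq2$, assume that $a_0\geq a_1>a_i$ for all $i\geq2$, and put
$$g=\gcd(a_0,a_1),\qquad \xi_i=\frac{a_0(a_1-1)}{g\,(a_i-1)}\quad(2\leq i\leq d).$$
If $Y_a$ is resolved by normalized Nash blowups, then so is $X_{\sigma_\xi}$.
\end{lemma}

\emph{Proof}. Let $Z$ be the toric variety of dimension $d+1$ whose monomials are the Laurent monomials in $x_0,\dots,x_d$ that are non-negative on the cone of weights
$$\kappa=\{n\in\R^{d+1}_{\geq0}\mid a_0n_0=a_1n_1,\ \ (a_i-1)n_i\geq(a_1-1)n_1\text{ for }i\geq2\}.$$
Write $(n_0,n_1)=s\,(a_1/g,\,a_0/g)$. In the lattice coordinates $(s,n_2,\dots,n_d)$, the cone $\kappa$ is generated by $(1,\xi)$ and $e_2,\dots,e_d$, so it is dual to $\sigma_\xi$. Hence $Z\cong X_{\sigma_\xi}\times\mathbb{G}_m$, where the second factor has coordinate $y=x_0^{a_0/g}/x_1^{a_1/g}$.

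Since $a_i<a_1$, the monomials $x_i^{a_i}/x_1^{a_1}$ for $i\geq2$ are regular on $Z$ and vanish on its closed orbit. Therefore the hypersurface
$$Y'=\Big\{1+y^g+\sum_{i\geq2}x_i^{a_i}/x_1^{a_1}=0\Big\}\subset Z$$
meets the closed orbit in the $g$ points where $y^g=-1$. At such a point $v$, the projection $Y'\to X_{\sigma_\xi}$ is \'etale and sends $v$ to the fixed point. In particular, a neighborhood of $v$ in $Y'$ is normal and maps birationally to $Y_a$.

The Nash blowup of $Y_a$ is the blowup of the Jacobian ideal $(x_0^{a_0-1},\dots,x_d^{a_d-1})$. The ratios $z_i=x_i^{a_i-1}/x_1^{a_1-1}$ are regular on $Z$. For $i\geq2$ this holds by the definition of $\kappa$, and for $i=0$ it holds because $n_0\leq n_1$ on $\kappa$. So the neighborhood of $v$ maps to $\Nash(Y_a)$. Up to units, $x_1,z_2,\dots,z_d$ are monomials on the $d$ rays of $\sigma_\xi$, so their common zero locus in $Z$ is the closed orbit. The map to $\Nash(Y_a)$ is thus quasi-finite at $v$. By Zariski's Main Theorem, a neighborhood of $v$ is open in the normalized Nash blowup of $Y_a$.

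If $Y_a$ is resolved, it follows that some normalized iterate of $X_{\sigma_\xi}$ is smooth over a neighborhood of the fixed point. By torus invariance it is smooth everywhere. $\blacksquare$\\

\begin{thm}\label{Brieskorn}
Let $d\geq4$. The proportion of exponents $a\in\{2,\dots,N\}^{d+1}$ for which $Y_a$ is resolved by normalized Nash blowups tends to $0$ as $N\to\infty$.
\end{thm}

\emph{Proof}. Tuples with a repeated entry have density zero. By symmetry we may therefore restrict to tuples with $a_0>a_1>a_i$ for all $i\geq2$. Fix $\varepsilon>0$. After discarding a proportion $O(\varepsilon)$ of them, we may also assume that $a_1\geq\varepsilon N$ and $g\leq1/\varepsilon$.

Fix $a_0$ and $a_1$, and put $M=a_0(a_1-1)/g$. For large $N$ we have $\varepsilon^3N^2/2\leq M\leq N^2$. The coordinates of the vector $\xi$ in Lemma~\ref{etale} are $M/b_i$, where the $b_i=a_i-1$ range independently over $\{1,\dots,a_1-2\}$.

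Fix an integer $h\neq0$ and a real number $\eta>0$. On the interval $\eta N\leq b\leq N$, the second derivative of $hM/b$ has absolute value between two positive multiples of $1/N$, with constants depending only on $h,\varepsilon,\eta$. Van der Corput's second derivative estimate \cite[Theorem 2.2]{GK} gives
$$\sum_{\eta N\leq b\leq a_1-2}e^{2\pi ihM/b}=O(\sqrt N).$$
The remaining terms contribute at most $\eta N$, and $\eta$ is arbitrary. By Weyl's criterion, $\xi$ becomes equidistributed in $(\R/\Z)^{d-1}$, uniformly in the admissible pairs $(a_0,a_1)$. So the proportion of tuples with $\xi\in\Xi$ tends to $1$, and for these $Y_a$ is not resolved, by Lemmas~\ref{measure} and \ref{etale}. Letting $\varepsilon\to0$ completes the proof. $\blacksquare$\\

In particular, neither good behavior of the Rees algebra of the module of differentials nor mildness of the singularity prevents failure.

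\begin{cor}
For every $d\geq4$ there is a positively graded $d$-dimensional hypersurface ring $R$ with an isolated singularity such that $\Omega_k(R)$ is of linear type, $\mathcal{R}(\Omega_k(R))$ is a complete intersection, and $\mathrm{Spec}(R)$ is not resolved by normalized Nash blowups. For $d\geq6$, the singularity can be chosen rational and of multiplicity two.
\end{cor}

\emph{Proof}. The coordinate ring of $Y_a$ has an isolated singularity of embedding dimension $d+1\leq2d-1$. By results of Avramov and of Simis, Ulrich and Vasconcelos, recalled in \cite[Theorems 2.4 and 2.6]{CD}, the module $\Omega_k(R)$ is of linear type and its symmetric algebra is a complete intersection. The first assertion now follows from Theorem~\ref{Brieskorn}.

For the second, choose $a_0,\dots,a_4$ as in Lemma~\ref{etale} with $\xi\in\Xi$, and put $a_i=2$ for $i\geq5$. The new coordinates $\xi_i$ are integers, so the toric variety in Lemma~\ref{etale} is only multiplied by $\mathbb{A}^{d-4}$. Hence $Y_a$ is not resolved. For $d\geq6$ we have $\sum1/a_i>1$, so $Y_a$ has a rational singularity \cite{Flenner}. $\blacksquare$\\

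The proof of Lemma~\ref{measure} uses nothing about the dimension except the existence of one persistent cone. So a single strongly persistent cone in $\R^3$ would extend Theorem~\ref{main}(c) and Theorem~\ref{Brieskorn} to threefolds. We do not know whether such a cone exists. Our argument also gives no rate of convergence, and the experiments in \cite{CDLLc} suggest that failure becomes typical only for groups of very large order.

\end{document}
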